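\documentclass[a4paper]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[left=3.5cm, right=3.5cm, top=3.5cm, bottom=3.5cm]{geometry}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Fuk}{\mathrm{Fuk}}
\newcommand{\II}{\mathrm{I\!I}}
\def\lto{\longrightarrow}
\def\leq{\leqslant}
\def\geq{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}


\begin{document}

\title{The failure of the K\"unneth theorem for the Fukaya category of a product of projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
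We show that the Fukaya category of a fake projective plane $X$ is zero: no embedded oriented Lagrangian, with any bounding cochain, has non-zero Floer cohomology. The Fukaya category of $X\times\overline X$ is not zero. Hence the K\"unneth theorem for Fukaya algebras does not extend to an equivalence of Fukaya categories, even for smooth projective varieties. We also construct an immersed Lagrangian in $X$ with non-zero Floer cohomology, by doubling a surface of Kahn--Markovic type. As a corollary, the immersed Lagrangians of a closed symplectic manifold need not be generated by the embedded ones.
\end{abstract}

\section{Introduction}

Lagrangian Floer theory attaches a filtered $A_\infty$-algebra $\mF(L)$ to each closed, oriented, relatively spin Lagrangian submanifold $L$ of a symplectic manifold $M$, see \cite{FOOO,Fuk}. A bounding cochain $b$ on this algebra determines a Floer cohomology ring $HF(L,b)$, and we call the pair $(L,b)$ a \emph{brane}. Branes are the objects of the Fukaya category $\Fuk(M)$, see \cite{AFOOO}. A brane is a zero object exactly when its Floer cohomology vanishes. Here and below, Lagrangians are embedded unless we say otherwise.

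Amorim \cite{Amo} proved that $\mF(L_1\times L_2)$ is the tensor product of $\mF(L_1)$ and $\mF(L_2)$. He deduced that
\begin{equation}\label{kunneth}
HF(L_1\times L_2,b_1\boxtimes b_2)\cong HF(L_1,b_1)\otimes_\Lambda HF(L_2,b_2).
\end{equation}
Fukaya \cite{Fuk2} promoted this to a K\"unneth functor
$$\Fuk(M_1)\otimes\Fuk(M_2)\lto\Fuk(M_1\times M_2).$$
To compute the Fukaya category of a product from those of its factors, one still needs the product branes to split-generate the target.

This is a question about the existence of Lagrangians. The product $M\times\overline M$ always contains the diagonal, and one asks whether $M$ has enough branes to recover it. Enough branes have been found in the standard four-torus \cite{AS}, in closed surfaces (see \cite{AuS}) and in Calabi--Yau hypersurfaces \cite{She}, among other examples. Some rationality assumption is clearly needed. If the periods of a K\"ahler-type symplectic form on a four-torus or a K3 surface are independent over $\QQ$, then every oriented Lagrangian is a null-homologous torus, and its Maslov class cannot vanish \cite{EV}; compare \cite{AS,SS}. For projective varieties this obstruction is absent. The expectation, going back to Kontsevich \cite{Kon}, is that the Fukaya category is large enough for its Hochschild cohomology to be the quantum cohomology.

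In this paper we show that the Fukaya category of a smooth projective surface can be zero. We know of no earlier projective example. Recall that a \emph{fake projective plane} is a smooth complex projective surface that has the Betti numbers of $\CC P^2$ and is not isomorphic to it. The first one was found by Mumford \cite{Mum}, and there are exactly one hundred \cite{PY,CS}. We write $\overline X$ for $X$ with the conjugate complex structure and the opposite K\"ahler form. It is again a fake projective plane.

\begin{thm}\label{main}
Let $X$ be a fake projective plane, equipped with any K\"ahler form.
\begin{itemize}
\item[{\bf(a)}] Every brane in $X$ has vanishing Floer cohomology, that is, $\Fuk(X)=0$. More generally, if $N$ is any closed symplectic manifold, then every brane supported on a product Lagrangian $L_1\times L_2\subset X\times N$ has vanishing Floer cohomology.
\item[{\bf(b)}] The diagonal in $X\times\overline X$ supports a brane whose Floer cohomology is $H^*(X;\Lambda)$.
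\item[{\bf(c)}] There are a closed oriented surface $S$ and a Lagrangian immersion $S\lto X$ with transverse double points, such that zero is a bounding cochain and the Floer cohomology contains $H^*(S;\Lambda)$ as a direct summand.
\end{itemize}
\end{thm}

Part (a) allows local systems and bulk deformations. It also allows bounding cochains on $L_1\times L_2$ that are not of the form $b_1\boxtimes b_2$. We record three consequences before discussing the proof.

\begin{cor}
Let $N$ be a point, or any closed symplectic manifold with $\Fuk(N)\neq0$. Then the K\"unneth functor
$$\Fuk(X)\otimes\Fuk(\overline X\times N)\lto\Fuk(X\times\overline X\times N)$$
has zero source and non-zero target. In particular, in every complex dimension at least four there is a product of two smooth projective varieties whose Fukaya category is not split-generated by product Lagrangians.
\end{cor}
\begin{proof}
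The source vanishes by (a). By (b) and \eqref{kunneth}, the product of the diagonal with a non-zero brane in $N$ is a non-zero object of the target. For the last statement take $N$ to be a power of an elliptic curve, with a product of non-contractible circles as the brane.
\end{proof}

\begin{cor}
The Hochschild homology and cohomology of $\Fuk(X)$ vanish. Hence neither is isomorphic to $QH^*(X)$, and no collection of branes in $X$ satisfies the generation criterion of \cite{Abo,AFOOO}. Every closed oriented Lagrangian in $X$ bounds a non-constant $J$-holomorphic disk, for every compatible $J$.
\end{cor}
\begin{proof}
The first two statements follow from $\Fuk(X)=0$. If $L$ bounded no such disk, then $b=0$ would be a bounding cochain with $HF(L,0)=H^*(L;\Lambda)$, contradicting (a).
\end{proof}

On a closed surface of genus at least two, finitely many embedded curves split-generate the whole Fukaya category, immersed curves included; see \cite{AuS}. In the next dimension this fails as badly as it can.

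\begin{cor}
The Fukaya category of oriented immersed Lagrangians in $X$, defined in \cite{AJ,Fuk2}, is not split-generated by its embedded objects.
\end{cor}
\begin{proof}
All embedded objects are zero by (a), and (c) provides a non-zero object.
\end{proof}

Two things are left open. We say nothing about non-orientable Lagrangians, which are objects in characteristic two. We also do not know whether products of \emph{immersed} Lagrangians split-generate the diagonal of $X\times\overline X$.

We now explain the proof. By a \emph{ball quotient} we mean a closed manifold $X=\Gamma\backslash\BB$, where $\BB\subset\CC^2$ is the complex hyperbolic plane and $\Gamma\subset PU(2,1)$ is a torsion-free cocompact lattice. It carries the invariant K\"ahler form $\omega$ and its metric. Fake projective planes are ball quotients by Yau's theorem \cite{Yau}, and their lattices are arithmetic by theorems of Klingler \cite{Kli} and Yeung \cite{Yeu}. Theorem \ref{main} will follow from three results about ball quotients. The first is short.

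\begin{thm}\label{tori}
Let $L_1$ be a Lagrangian torus in a ball quotient $X$, and let $L_2$ be a closed Lagrangian in a closed symplectic manifold $N$, possibly a point. Then every brane supported on $L_1\times L_2$ has vanishing Floer cohomology.
\end{thm}

The other two produce the immersed Lagrangian, and they take up most of the paper. We call an immersion $u:S\lto X$ of a surface \emph{$\epsilon$-real} if
$$|\II(e,e)|\leq\epsilon\quad\text{and}\quad|u^*\omega(e,e')|\leq\epsilon$$
for all unit vectors $e,e'$ tangent to $S$ at the same point. Here $S$ carries the induced metric and $\II$ is the second fundamental form.

\begin{thm}\label{surfaces}
Let $X$ be an arithmetic ball quotient and let $\epsilon>0$. There are a closed connected oriented surface $S$ and an $\epsilon$-real immersion $u:S\lto X$ such that $\int_Su^*\omega=0$.
\end{thm}

\begin{thm}\label{straighten}
Let $X$ be a ball quotient and let $u:S\lto X$ be a $\frac14$-real immersion of a closed connected oriented surface with $\int_Su^*\omega=0$. Then there are a covering $\widehat X\lto X$ and a Lagrangian embedding $S\lto\widehat X$ which is a homotopy equivalence.
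\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
Since $b_2(X)=1$, every K\"ahler form is cohomologous to a multiple of the invariant one. By Moser's theorem, and after rescaling, we may assume it is the invariant form $\omega$.

Let $L_1\subset X$ be a closed connected oriented Lagrangian. The class $[\omega]$ spans $H^2(X;\RR)$ and integrates to zero on $L_1$, so $[L_1]=0$ in $H_2(X;\RR)$. The normal bundle of $L_1$ is $T^*L_1$, so $\chi(L_1)=-[L_1]\cdot[L_1]=0$. Thus $L_1$ is a torus. The factors of an oriented product are orientable, so (a) follows from Theorem \ref{tori}.

The diagonal $\Delta$ is relatively spin, with background class the pull-back of $w_2(X)$ from the first factor. As $X$ is aspherical and $\Delta$ is $\pi_1$-injective, we have $\pi_2(X\times\overline X,\Delta)=0$. There are therefore no non-constant holomorphic disks, and $\mF(\Delta)$ is the de Rham algebra of $X$. This proves (b).

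Theorems \ref{surfaces} and \ref{straighten} give a Lagrangian $S\subset\widehat X$ with $\pi_2(\widehat X,S)=0$. After a small Hamiltonian perturbation in $\widehat X$, its projection to $X$ has only transverse double points. Then (c) follows from Lemma \ref{immersed} below.
\end{proof}

The main input to Theorem \ref{surfaces} comes from outside symplectic topology. Kahn and Markovic \cite{KM} constructed nearly geodesic surfaces in closed hyperbolic three-manifolds. Their construction was extended to complex hyperbolic manifolds by Hamenst\"adt \cite{Ham}, and in the quantitative form that we need by Kahn, Labourie and Mozes \cite{KLM}. The resulting surfaces are nearly Lagrangian at every point. However, their genus is not bounded, and their symplectic area need not be zero. A non-zero area prevents any deformation to a Lagrangian.

To cancel the area, we rotate the surface by an angle close to $\pi$ about one of its closed geodesics. Arithmeticity lets us do this with an isometry of $\BB$ that commensurates $\Gamma$. Along the geodesic, the rotated surface is almost tangent to the original one, with the opposite orientation. Cutting finite covers of both along the geodesic and regluing them crosswise gives a connected surface of area zero. Crosswise regluing of covers is a familiar device for hyperbolic three-manifolds, see \cite{KM2}.

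The paper is arranged as follows. Section \ref{floer} collects what we need from Floer theory, and Section \ref{ball} what we need from complex hyperbolic geometry. Theorem \ref{tori} is proved in Section \ref{embedded}, Theorem \ref{surfaces} in Section \ref{doubling} and Theorem \ref{straighten} in Section \ref{moser}. An appendix recalls the barycentric extension of a boundary map.

\vspace{.3cm}
\noindent{\bf Conventions:} We denote by $\Lambda_0$ the Novikov ring over $\RR$ or $\CC$, and by $\Lambda$ its field of fractions. Floer cohomology is always taken over $\Lambda$. Lagrangians are connected. We write $G=PU(2,1)$, and $\HH$ for the oriented hyperbolic plane of curvature $-1$.

\section{Floer cohomology and coverings}\label{floer}

\subsection{Embedded Lagrangians}

The Fukaya algebra is defined when the ambient manifold is closed or convex at infinity. For us the latter means that there are a compatible almost complex structure $J$ and a proper $J$-plurisubharmonic function that is bounded below. All perturbations are compactly supported, so the maximum principle confines the relevant curves to a compact set.

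The operations $\m_{k,\beta}$ are defined by the moduli spaces of stable disks with boundary on $L$. Up to quasi-isomorphism, $\mF(L)$ does not depend on $J$ or on the perturbations \cite[Theorem 14.2]{Fuk}. One may twist the operations by a flat line bundle on $L$ with holonomy in $\Lambda_0^\times$, and by a bulk class on $M$. We allow both and omit them from the notation. A bounding cochain is a solution of
$$\sum_{k\geq0}\m_k(b,\ldots,b)\in\Lambda_0\cdot e_L,$$
where $e_L$ is the unit. We use the following consequence of Hamiltonian invariance.

\begin{thm}[Fukaya--Oh--Ohta--Ono {\cite{FOOO,FOOOt1,FOOOt2}}]\label{displace}
If a compactly supported Hamiltonian isotopy displaces $L$ from itself, then $HF(L,b)=0$ for every bounding cochain $b$.
\end{thm}

It is a standard observation that the displacement may take place in a covering space.

\begin{lem}\label{cover}
Let $p:\widehat M\lto M$ be a covering of a closed symplectic manifold. Assume $\widehat M$ is convex at infinity for the lift of some compatible $J$. Let $\widehat L\subset\widehat M$ be a Lagrangian that $p$ maps diffeomorphically onto a Lagrangian $L\subset M$. If $\widehat L$ is displaceable, then every brane supported on $L$ has vanishing Floer cohomology.
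\end{lem}
\begin{proof}
The domain of a stable disk is simply connected and has connected boundary. Hence each continuous map from such a domain to $(M,L)$ has a unique lift to $(\widehat M,\widehat L)$. Composition with $p$ therefore identifies the moduli spaces of stable disks for $\widehat L$ with those for $L$, preserving areas, Maslov indices and boundary evaluation maps. It also identifies the spaces of nearby maps from which the Kuranishi charts are built.

Pull back the relative spin structure, the line bundle, the bulk class and all perturbation data. With these choices $\mF(\widehat L)=\mF(L)$. A bounding cochain on $L$ is then a bounding cochain on $\widehat L$ with the same Floer cohomology, and Theorem \ref{displace} applies.
\end{proof}

\subsection{Immersed Lagrangians}

Let $i:S\lto M$ be a Lagrangian immersion of a closed, oriented, spin manifold, with only transverse double points. Akaho and Joyce \cite{AJ} define its Fukaya algebra; see \cite{Fuk2} for the de Rham version. The underlying complex is the direct sum of two parts. One is the cochain complex of $S$. The other has one generator for each ordered pair $x_-\neq x_+$ with $i(x_-)=i(x_+)$.

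The operations count stable disks in $M$ together with a lift of the boundary to $S$. This lift jumps from $x_-$ to $x_+$ at the marked points labelled by $(x_-,x_+)$, which we call corners. It is continuous elsewhere.

\begin{lem}\label{immersed}
Let $p:\widehat M\lto M$ be a covering of a closed symplectic manifold. Let $S\subset\widehat M$ be a closed, oriented, spin Lagrangian with $\pi_2(\widehat M,S)=0$, such that $p|_S$ has only transverse double points. Then zero is a bounding cochain for $p|_S$, and $H^*(S;\Lambda)$ is a direct summand of the resulting Floer cohomology.
\end{lem}
\begin{proof}
Let $v:D^2\lto M$ be a continuous disk with a lift of its boundary to $S$, continuous except possibly at $1\in\partial D^2$. Lift $v$ to $\widehat v:D^2\lto\widehat M$ so that it agrees with the boundary lift at one point. By uniqueness of path lifting, the two agree on all of $\partial D^2\setminus\{1\}$. Both one-sided limits at $1$ are then equal to $\widehat v(1)$, so there is no corner. Moreover $\widehat v$ represents an element of $\pi_2(\widehat M,S)=0$, so $v$ has zero area.

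Smoothing the nodes of a stable disk gives a continuous disk with the same corners and area. So there is no stable disk with exactly one corner, and no non-constant one without corners. Hence $\m_0=0$. For the same reason, $\m_1$ has no component between the cochains of $S$ and the double point generators, in either direction, and on the cochains of $S$ it is the classical differential up to sign. The cochains of $S$ therefore split off from the Floer complex.
\end{proof}

\section{The complex hyperbolic plane}\label{ball}

A general reference for this section is \cite{Gol}. On the unit ball $\BB\subset\CC^2$ we use the form
$$\omega=-\tfrac i2\,\partial\bar\partial\log(1-|z_1|^2-|z_2|^2).$$
The sectional curvatures of its metric lie in $[-4,-1]$. The subset $\BB\cap\RR^2$ is a totally geodesic Lagrangian plane of curvature $-1$. We fix an isometry $\iota:\HH\lto\BB\cap\RR^2$ and use the same letter for its boundary map $\partial\HH\lto\partial\BB$. These maps are equivariant for a homomorphism $PSL_2(\RR)\lto G$.

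The Cayley transform identifies $\BB$ with the domain
$$\{(w,z)\in\CC^2:\ y>0\},\qquad y=\operatorname{Im}w-|z|^2,\qquad\omega=-\tfrac i2\,\partial\bar\partial\log y.$$
The elements of $G$ fixing the boundary points $0$ and $\infty$ are the maps
\begin{equation}\label{lox}
a_{l,\theta}(w,z)=(e^lw,\ e^{l/2+i\theta}z),\qquad(l,\theta)\in\RR\times\RR/2\pi\ZZ.
\end{equation}
The group $G$ is transitive on oriented geodesics. So for each oriented geodesic $\lambda$, the group $Z_\lambda$ of elements fixing both its endpoints is conjugate to \eqref{lox}. Since it is abelian, it has a canonical parametrization $(l,\theta)\mapsto a^\lambda_{l,\theta}$. This depends continuously on $\lambda$ and satisfies $g\,a^\lambda_{l,\theta}\,g^{-1}=a^{g\lambda}_{l,\theta}$.

Let $\ell\subset\HH$ be an oriented geodesic with $\iota(\ell)=\{z_1\in\RR,\ z_2=0\}$, and let $r$ be the reflection of $\HH$ in $\ell$. The element $R=a^{\iota(\ell)}_{0,\pi}$ is the only element of order two in $Z_{\iota(\ell)}$, so it is the map $(z_1,z_2)\mapsto(z_1,-z_2)$. In particular
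\begin{equation}\label{flip}
R\circ\iota\circ r=\iota.
\end{equation}

Now let $\Gamma\subset G$ be a torsion-free cocompact lattice. Every $a\neq1$ in $\Gamma$ is loxodromic: it equals $a^\lambda_{l,\theta}$ for some $l>0$ and a unique oriented geodesic $\lambda$, its axis. The endpoints of $\lambda$ are its only fixed points on $\partial\BB$, and its centralizer in $G$ is $Z_\lambda$. A torsion-free discrete subgroup of $\RR\times\RR/2\pi\ZZ$ is cyclic, so every abelian subgroup of $\Gamma$ is cyclic.

\begin{lem}\label{cyclic}
Let $C\subset\Gamma$ be a cyclic subgroup. Then $C\backslash\BB$ is symplectomorphic to $\CC^2$ if $C$ is trivial, and to $T^*S^1\times\CC$ otherwise. It is convex at infinity for its complex structure.
\end{lem}
\begin{proof}
Write $w=u+iv$ and $z=x_1+ix_2$. With $d^c=i(\bar\partial-\partial)$ we have
$$d^cy=-du-2(x_1dx_2-x_2dx_1),\qquad\omega=-\tfrac14\,d(d^cy/y).$$
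The functions
$$s=\log y,\qquad p=\frac{u}{4y},\qquad\zeta=\frac{z}{\sqrt y}$$
are global coordinates on $\BB$, with values in $\RR\times\RR\times\CC$. Substituting gives
$$\omega=dp\wedge ds+\tfrac i2\,d\zeta\wedge d\bar\zeta.$$
This settles the trivial case.

Otherwise we may conjugate and assume that $C$ is generated by $a_{l,\theta}$ with $l>0$. This map acts by $(s,p,\zeta)\mapsto(s+l,p,e^{i\theta}\zeta)$. Choose a real representative of $\theta$ and put
$$\kappa=\theta/l,\qquad\zeta'=e^{-i\kappa s}\zeta,\qquad p'=p+\tfrac\kappa2|\zeta|^2.$$
Then $\omega=dp'\wedge ds+\frac i2\,d\zeta'\wedge d\bar\zeta'$, and the generator acts by $(s,p',\zeta')\mapsto(s+l,p',\zeta')$. The quotient is $T^*(\RR/l\ZZ)\times\CC$.

For convexity, take the squared distance to the axis, or to a point if $C$ is trivial. This function is smooth, convex and $C$-invariant, and it is proper on the quotient. A convex function on a K\"ahler manifold is plurisubharmonic.
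\end{proof}

Recall that $c\in G$ \emph{commensurates} $\Gamma$ if $\Gamma\cap c^{-1}\Gamma c$ has finite index in both $\Gamma$ and $c^{-1}\Gamma c$. The next lemma is our only use of arithmeticity.

\begin{lem}\label{dense}
Let $\Gamma$ be arithmetic and let $\lambda$ be the axis of an element $a\neq1$ of $\Gamma$. Then the elements of $Z_\lambda$ that commensurate $\Gamma$ are dense in $Z_\lambda$.
\end{lem}
\begin{proof}
By definition there are a connected semisimple group $\mathbf G$ over $\QQ$ and a surjective homomorphism $\pi:\mathbf G(\RR)^\circ\lto G$ with compact kernel, such that the image of the integral points is commensurable with $\Gamma$. The images of rational points then commensurate $\Gamma$.

Some power $a^k$ with $k>0$ is the image of an integral point $\delta$. Let $\mathbf Z$ be the identity component of the centralizer of $\delta$ in $\mathbf G$. It is a connected linear algebraic group over $\QQ$. The Lie algebra of $\mathbf G(\RR)$ is the direct sum of the Lie algebras of $G$ and of $\ker\pi$, and $\delta$ acts on the first summand as $a^k$ does. Since the centralizer $Z_\lambda$ of $a^k$ is connected, it follows that $\pi(\mathbf Z(\RR)^\circ)=Z_\lambda$.

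By the real approximation theorem \cite[Theorem 7.7]{PR}, the rational points of a connected linear algebraic group over $\QQ$ are dense in its real points. Applying this to $\mathbf Z$ proves the lemma.
\end{proof}

\section{Lagrangian tori}\label{embedded}

\begin{proof}[Proof of Theorem \ref{tori}]
The image $C$ of $\pi_1(L_1)\lto\Gamma$ is abelian, hence cyclic. Let $\widehat X=C\backslash\BB$. The torus $L_1$ lifts to a torus $\widehat L_1\subset\widehat X$ that projects diffeomorphically onto it.

Consider the covering $\widehat X\times N\lto X\times N$, with a product almost complex structure. By Lemma \ref{cyclic} the covering space is convex at infinity, and it is symplectomorphic to a product with one factor equal to $\CC$. A large translation in this factor displaces the compact set $\widehat L_1\times L_2$. Cutting off the Hamiltonian outside a compact neighborhood of the track of this set gives a compactly supported displacement. Lemma \ref{cover} now gives the result.
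\end{proof}

\section{Almost Lagrangian surfaces of area zero}\label{doubling}

In this section we prove Theorem \ref{surfaces}. Throughout, $X=\Gamma\backslash\BB$ is an arithmetic ball quotient.

\subsection{The surfaces of Kahn, Labourie and Mozes}

Give $\partial\BB=S^3$ its round metric. We use the following case of the quantitative surface subgroup theorem of \cite{KLM}.

\begin{thm}[Kahn--Labourie--Mozes]\label{klm}
Let $\Gamma\subset PU(2,1)$ be a cocompact lattice and let $\delta>0$. There are a torsion-free cocompact subgroup $\Pi\subset PSL_2(\RR)$, a homomorphism $\rho:\Pi\lto\Gamma$ and a continuous, injective, $\rho$-equivariant map $\xi:\partial\HH\lto\partial\BB$ with the following property. For every $h\in PSL_2(\RR)$ there is $g\in G$ such that $g\circ\xi\circ h$ is uniformly within $\delta$ of $\iota$.
\end{thm}

In the language of \cite{KLM}, $\rho$ is an Anosov representation whose limit curve $\xi$ is a Sullivan map with small constant. The relevant $\mathfrak{sl}_2$-triple is that of $PO(2,1)\subset PU(2,1)$. Its flag manifold is $\partial\BB$ and its circle maps are the maps $g\circ\iota$. It is even and has trivial centralizer. It satisfies their flip assumption, because the reflection $R$ lies in the connected abelian group $Z_{\iota(\ell)}$, which is the centralizer of the semisimple element of the triple.

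Apply the theorem with $\delta=1/n$ to obtain $\Pi_n$, $\rho_n$ and $\xi_n$. Let $F_n:\HH\lto\BB$ be the barycentric extension of $\xi_n$. By Proposition \ref{bary}, $F_n$ is smooth and $\rho_n$-equivariant, and the following holds:
\begin{itemize}
\item[$(*)$] For every sequence $h_n\in PSL_2(\RR)$ there is a sequence $g_n\in G$ such that $g_n\xi_nh_n\to\iota$ uniformly on $\partial\HH$ and $g_nF_nh_n\to\iota$ in $C^\infty_{\rm loc}(\HH,\BB)$.
\end{itemize}

\begin{defn}
Let $F$ be a smooth map from a surface to $\BB$ or to $X$, and let $q$ be a point of the surface. The \emph{defect} of $F$ at $q$ is $+\infty$ if $dF_q$ is not injective. Otherwise it is the smallest $\epsilon$ for which the two inequalities defining an $\epsilon$-real immersion hold at $q$.
\end{defn}

The defect is unchanged by reparametrizations and by the action of $G$. On immersions it depends continuously on the $2$-jet, and it vanishes identically for $\iota$. Since $PSL_2(\RR)$ is transitive on $\HH$, property $(*)$ shows that the defect of $F_n$ tends to zero uniformly on $\HH$.

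\subsection{The mirror surface}

Choose $\gamma_n\in\Pi_n$ with non-zero class in $H_1(\Pi_n;\QQ)$. Let $\ell_n\subset\HH$ be its oriented axis and let $r_n$ be the reflection in $\ell_n$. Note that $r_n$ commutes with $\gamma_n$.

Since $\xi_n$ is injective and equivariant, $\rho_n(\gamma_n)\neq1$. This element fixes the images under $\xi_n$ of the two endpoints of $\ell_n$. These images are therefore the endpoints of its axis $\lambda_n$, which we orient to match $\ell_n$. By Lemma \ref{dense} we can choose elements
$$c_n=a^{\lambda_n}_{l_n,\theta_n},\qquad(l_n,\theta_n)\to(0,\pi),$$
which commensurate $\Gamma$. Each $c_n$ commutes with $\rho_n(\gamma_n)$.

Let $A_n$ be the quotient by $\langle\gamma_n\rangle$ of the closed $3$-neighborhood of $\ell_n$. It is a compact annulus. We replace $\Pi_n$ by a subgroup of finite index which contains $\gamma_n$ and satisfies:
\begin{itemize}
\item[{\bf(i)}] $c_n\rho_n(\Pi_n)c_n^{-1}\subset\Gamma$;
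\item[{\bf(ii)}] $A_n$ embeds in the closed surface $\Sigma_n=\Pi_n\backslash\HH$.
\end{itemize}
For (i), take the preimage of $\Gamma\cap c_n^{-1}\Gamma c_n$. It has finite index, and it contains $\gamma_n$ because $c_n$ commutes with $\rho_n(\gamma_n)$. For (ii), pass to a further subgroup using Scott's theorem \cite{Sco}. This says that for a finitely generated subgroup $K$ of a surface group, any compact subset of $K\backslash\HH$ embeds in an intermediate finite covering of the surface.

The map $F_n$ is unaffected by this replacement, and it descends to $f_n:\Sigma_n\lto X$. The core of $A_n$ does not separate $\Sigma_n$, since its image in the original surface is non-zero in homology.

Now define
$$F'_n=c_n\circ F_n\circ r_n,\qquad\Sigma'_n=(r_n\Pi_nr_n)\backslash\HH.$$
The map $F'_n$ is equivariant for the homomorphism $r_n\alpha r_n\mapsto c_n\rho_n(\alpha)c_n^{-1}$, which takes values in $\Gamma$ by (i). So it descends to $f'_n:\Sigma'_n\lto X$. We orient both $\Sigma_n$ and $\Sigma'_n$ as quotients of $\HH$. Since $r_n$ reverses orientation and $c_n$ preserves $\omega$,
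\begin{equation}\label{opposite}
\int_{\Sigma'_n}(f'_n)^*\omega=-\int_{\Sigma_n}f_n^*\omega.
\end{equation}

The annulus $A_n$ also embeds in $\Sigma'_n$, with non-separating core. Both $F_n$ and $F'_n$ intertwine $\gamma_n$ with the same isometry $\rho_n(\gamma_n)$. The next lemma says that they almost agree near $\ell_n$.

\begin{lem}\label{tangent}
Let $h_n\in PSL_2(\RR)$ carry the oriented geodesic $\ell$ to $\ell_n$, and let $g_n$ be given by $(*)$. Then $g_nF'_nh_n\to\iota$ in $C^\infty_{\rm loc}$.
\end{lem}
\begin{proof}
The endpoints of $g_n\lambda_n$ are the images of the endpoints of $\ell$ under $g_n\xi_nh_n$. By $(*)$ the oriented geodesics $g_n\lambda_n$ converge to $\iota(\ell)$. Hence
$$g_nc_ng_n^{-1}=a^{g_n\lambda_n}_{l_n,\theta_n}\lto a^{\iota(\ell)}_{0,\pi}=R.$$
Using $r_nh_n=h_nr$ and then \eqref{flip}, we get
$$g_nF'_nh_n=(g_nc_ng_n^{-1})\circ(g_nF_nh_n)\circ r\lto R\circ\iota\circ r=\iota.\qedhere$$
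\end{proof}

\subsection{Proof of Theorem \ref{surfaces}}

We first make the two surfaces agree exactly on a collar. Fix a smooth function $\chi:[0,3]\lto[0,1]$ that equals $0$ on $[0,1]$ and $1$ on $[2,3]$. For $q$ within distance $3$ of $\ell_n$, let $F''_n(q)$ be the point at time $\chi(\operatorname{dist}(q,\ell_n))$ on the geodesic $[0,1]\lto\BB$ from $F_n(q)$ to $F'_n(q)$. The map $F''_n$ is smooth and intertwines $\gamma_n$ with $\rho_n(\gamma_n)$, so it descends to a map $A_n\lto X$.

Define $f''_n:\Sigma'_n\lto X$ to be this map on $A_n$, and $f'_n$ elsewhere. It is smooth, and sliding along the same geodesics gives a homotopy from $f''_n$ to $f'_n$. On the $1$-neighborhood of the core of $A_n$ it coincides with $f_n$.

We claim that the defect of $f''_n$ tends to zero uniformly. Outside $A_n$ this is clear, because the defect of $F'_n$ at $q$ is that of $F_n$ at $r_n(q)$. Let $q_n$ be any sequence of points within distance $3$ of $\ell_n$. Choose $h_n$ carrying $\ell$ to $\ell_n$ such that the points $h_n^{-1}(q_n)$ stay in a fixed compact set, and let $g_n$ be given by $(*)$. By $(*)$ and Lemma \ref{tangent}, both $g_nF_nh_n$ and $g_nF'_nh_n$ converge to $\iota$ in $C^\infty_{\rm loc}$. The map $g_nF''_nh_n$ is the geodesic interpolation between these two, with the fixed weight $\chi(\operatorname{dist}(\cdot,\ell))$. So it converges to $\iota$ as well, and the defect of $F''_n$ at $q_n$ tends to zero. This proves the claim.

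Now cut $\Sigma_n$ and $\Sigma'_n$ along the core of $A_n$. Glue the left side of the cut in $\Sigma_n$ to the right side of the cut in $\Sigma'_n$, and the left side of the cut in $\Sigma'_n$ to the right side of the cut in $\Sigma_n$. In both cases use the identification coming from $A_n$. The result is a closed oriented surface $S_n$. It is connected, because the core separates neither $\Sigma_n$ nor $\Sigma'_n$.

The maps $f_n$ and $f''_n$ agree near the core, so together they define a smooth map $u_n:S_n\lto X$. Near every point $u_n$ equals $f_n$ or $f''_n$. Hence it is an $\epsilon$-real immersion for $n$ large. Finally, since $f''_n$ is homotopic to $f'_n$, equation \eqref{opposite} gives
$$\int_{S_n}u_n^*\omega=\int_{\Sigma_n}f_n^*\omega+\int_{\Sigma'_n}(f''_n)^*\omega=0.$$
This completes the proof of Theorem \ref{surfaces}.

\section{From almost Lagrangian to Lagrangian}\label{moser}

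In this section we prove Theorem \ref{straighten}. The form $u^*\omega$ is small and exact, but we have no bound on its primitive. So we cannot correct $u$ inside a thin neighborhood. We work instead in the covering associated with $S$, where the correction can be spread over an arbitrarily long distance.

Let $\pi:\widehat X\lto S$ be the normal bundle of $u$, and let $t:\widehat X\lto[0,\infty)$ be the length of a normal vector. The following is a version of an argument of Uhlenbeck \cite{Uhl} for hyperbolic three-manifolds.

\begin{lem}\label{normal}
The normal exponential map $\exp:\widehat X\lto X$ is a covering. For the pulled-back metric, $|d\pi|\leq\frac43$ and $t$ is $1$-Lipschitz.
\end{lem}
\begin{proof}
Along the zero section, $\exp$ is a local diffeomorphism and $|d\pi|\leq1$. Consider a point $t\nu$ with $t>0$ and $\nu$ a unit normal vector. The differential of $\exp$ sends a tangent vector $V$ at this point to $dt(V)\,\partial_t+Y(t)$. Here $Y$ is a Jacobi field along the geodesic in the direction $\nu$, and $Y$ is orthogonal to this geodesic. Writing $e=d\pi(V)$, we have
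$$Y(0)=e,\qquad\langle Y'(0),e\rangle=-\langle\II(e,e),\nu\rangle\geq-\tfrac14|e|^2.$$
The curvature is at most $-1$, so $|Y|''\geq|Y|$ wherever $Y\neq0$. If $e\neq0$, Sturm comparison gives
$$|Y(t)|\geq\big(\cosh t-\tfrac14\sinh t\big)|e|\geq\tfrac34|e|.$$
If $e=0$, then $Y(t)\neq0$ unless $Y$ vanishes identically, since there are no conjugate points. Thus $\exp$ is a local diffeomorphism. The same formulas give $|d\pi|\leq\frac43$ and $|dt|\leq1$.

The function $t$ is proper and $1$-Lipschitz, so the pulled-back metric is complete. A local isometry from a complete manifold to a connected one is a covering.
\end{proof}

\begin{proof}[Proof of Theorem \ref{straighten}]
Pull back $\omega$ and the complex structure $J$ to $\widehat X$, and identify $S$ with the zero section. As $S$ is connected and $\int_Su^*\omega=0$, there is a $1$-form $\alpha$ on $S$ with $d\alpha=u^*\omega$. By Lemma \ref{normal} we can choose a compactly supported function $\varphi:\widehat X\lto[0,1]$, depending only on $t$ and equal to $1$ near $S$, with $|d\varphi|$ so small that
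$$\tfrac83\,\max|d\varphi|\cdot\max|\alpha|<\tfrac12.$$
For $\tau\in[0,1]$ put
$$\omega_\tau=\omega-\tau\,d(\varphi\,\pi^*\alpha)=\omega-\tau\varphi\,\pi^*u^*\omega-\tau\,d\varphi\wedge\pi^*\alpha.$$
For a unit tangent vector $V$, the bounds $|u^*\omega|\leq\frac14$ and $|d\pi|\leq\frac43$ give
$$\omega_\tau(V,JV)\geq1-\tfrac14\cdot\big(\tfrac43\big)^2-\tfrac12>0.$$
So every $\omega_\tau$ is symplectic.

The primitive $\varphi\,\pi^*\alpha$ has compact support. Moser's argument therefore gives a compactly supported isotopy $\psi_\tau$ of $\widehat X$ with $\psi_\tau^*\omega_\tau=\omega$. The restriction of $\omega_1$ to $S$ is $u^*\omega-d\alpha=0$, so $\psi_1^{-1}(S)$ is Lagrangian for $\omega$. It is isotopic to the zero section of the vector bundle $\widehat X$, so its inclusion is a homotopy equivalence.
\end{proof}

\appendix
\section{The barycentric extension}

We recall the construction of Douady and Earle \cite{DE}, in the form given by Besson, Courtois and Gallot \cite{BCG}, and check the properties used in Section \ref{doubling}.

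\begin{prop}\label{bary}
To each continuous injective map $\xi:\partial\HH\lto\partial\BB$ one can assign a smooth map $F_\xi:\HH\lto\BB$ such that:
\begin{itemize}
\item[{\bf(a)}] $F_{g\xi h}=g\circ F_\xi\circ h$ for all $g\in G$ and $h\in PSL_2(\RR)$;
\item[{\bf(b)}] $F_\iota=\iota$;
\item[{\bf(c)}] if $\xi_n\to\iota$ uniformly, then $F_{\xi_n}\to\iota$ in $C^\infty_{\rm loc}$.
\end{itemize}
\end{prop}
\begin{proof}
For $x\in\BB$ and $\eta\in\partial\BB$ let
$$\beta(x,\eta)=\tfrac12\log\frac{|1-\langle x,\eta\rangle|^2}{1-|x|^2}$$
be the Busemann function. For $q\in\HH$ let $\nu_q$ be the harmonic probability measure on $\partial\HH$. Its density with respect to a fixed such measure is the Poisson kernel, which is smooth in $q$. Put
$$B_\xi(q,x)=\int_{\partial\HH}\beta(x,\xi(\vartheta))\,d\nu_q(\vartheta).$$
This is a smooth function on $\HH\times\BB$.

Since $\xi$ is injective, the measure $\xi_*\nu_q$ has no atoms. For such a measure, the function $x\mapsto B_\xi(q,x)$ tends to $+\infty$ at infinity and has positive definite Hessian \cite[Appendix A]{BCG}. We define $F_\xi(q)$ to be its unique critical point. By the implicit function theorem, $F_\xi$ is smooth.

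Part (a) holds because $h_*\nu_q=\nu_{h(q)}$ and because $\beta(gx,g\eta)-\beta(x,\eta)$ does not depend on $x$. By (a), the point $F_\iota(q)$ is fixed by the image in $G$ of the stabilizer of $q$. This image is conjugate to $SO(2)\subset U(2)$, which fixes only the origin of $\BB$. So $F_\iota(q)=\iota(q)$, proving (b).

For (c), differentiating under the integral shows that $B_{\xi_n}\to B_\iota$ in $C^\infty_{\rm loc}(\HH\times\BB)$. The critical points of $B_\iota(q,\cdot)$ are non-degenerate. By the implicit function theorem, over any compact subset of $\HH$ and for $n$ large, the functions $B_{\xi_n}(q,\cdot)$ have critical points that converge smoothly to $\iota(q)$. By uniqueness these are the points $F_{\xi_n}(q)$.
\end{proof}

\end{document}
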